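\documentclass[12pt,fleqn]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\dy}{\partial_y}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\numberwithin{equation}{section}

\title{\bf Monotonicity and symmetry of positive solutions of $p$-Laplacian problems with sign-changing nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the moving plane theorem for $-\Delta_p\, u = f(u)$ for every $p > 1$ and every continuous $f$, of any sign, that satisfies a one-sided growth condition at its positive zeros. The result holds in bounded open sets in all dimensions, and in half-spaces in dimensions two and three. For $p > 2$ we also prove monotonicity in half-spaces of arbitrary dimension for a large class of sign-changing nonlinearities, and derive Liouville theorems. The proofs replace the comparison principle by an integral inequality for the chords of the superlevel sets of $u$.
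\end{abstract}

\section{Introduction}

Much of the qualitative theory of positive solutions of elliptic problems rests on the method of moving planes. We consider the problem
\begin{equation} \label{P}
\left\{\begin{aligned}
- \Delta_p\, u & = f(u) && \text{in } \Omega\\
u & > 0 && \text{in } \Omega\\
u & = 0 && \text{on } \partial \Omega,
\end{aligned}\right.
\end{equation}
where $\Omega \subset \R^N$ is open, $N \ge 2$, $1 < p < \infty$, and $\Delta_p\, u = \divg(|\nabla u|^{p-2}\, \nabla u)$. A model case is the semipositone problem with critical Trudinger-Moser growth,
\begin{equation} \label{TM}
p = N, \qquad f(t) = \lambda\, t^{N-1} e^{\beta t^{N/(N-1)}} - \mu, \qquad \lambda, \beta, \mu > 0,
\end{equation}
solved by Perera and Sim \cite{PS} for small $\mu$ when $\lambda$ is below the first eigenvalue. For $N \ge 3$ it combines a degenerate operator with a nonlinearity that changes sign, and the method of moving planes has not been available in this situation.

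For $p = 2$ and locally Lipschitz $f$, the basic results are those of Gidas, Ni, and Nirenberg \cite{GNN} and Berestycki and Nirenberg \cite{BN} in bounded domains, and of Dancer \cite{Da} and Berestycki, Caffarelli, and Nirenberg \cite{BCN} in half-spaces (see also \cite{CEG} for $f(0) < 0$). In smooth bounded domains, Damascelli and Pacella \cite{DP} treated $1 < p < 2$, and Damascelli and Sciunzi \cite{DS1,DS2} treated $p > 2$ with $f > 0$. Brock \cite{Br} allowed all $p$ and continuous $f$ in symmetric domains. He obtained a local form of symmetry, which yields radial symmetry in balls under conditions on the zeros of $f$ (see also \cite{BT,CWZ}, and \cite{DF} for non-Lipschitz semilinear problems). In half-spaces, monotonicity was proved for $f > 0$ by Farina et al.\ \cite{FMRS,FMS}, and for sign-changing $f$ with $f(0) \ge 0$ and $(2N+2)/(N+2) < p < 2$ by Esposito et al.\ \cite{EFMS}. When $p > 2$ and $f$ changes sign, the comparison principles behind the moving plane arguments are not known at points where $\nabla u$ and $f(u)$ both vanish.

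Our purpose is to overcome this obstacle. Write $x = (x',y) \in \R^{N-1} \times \R$, $x^\tau = (x',2\tau - y)$, and $u_\tau(x) = u(x^\tau)$. We assume throughout that $\Omega \subset \set{y > 0}$. We call $\tau_0 > 0$ {\em admissible} if $x^\tau \in \Omega$ whenever $x \in \Omega$ and $y < \tau \le \tau_0$. By a {\em solution} of \eqref{P} we mean a weak solution $u \in C(\overline{\Omega}) \cap C^1(\Omega)$ whose gradient is uniformly continuous on bounded subsets of $\Omega$. We extend it by zero to $\R^N$. If $\partial \Omega$ is smooth, locally bounded weak solutions have this regularity (see \cite{Li,To}). The function $f$ is continuous on $[0,\infty)$, and we use the condition
\begin{equation} \label{H}
\liminf_{t \downarrow m}\, \frac{f(t)}{(t - m)^{p-1}} > - \infty \quad \text{for every zero $m > 0$ of $f$}.
\end{equation}

\begin{theorem} \label{Theorem 1}
Let $1 < p < \infty$, let $f$ be continuous and satisfy \eqref{H}, let $\tau_0$ be admissible, and let $u$ be a solution of \eqref{P}. Assume either that $\Omega \cap \set{y < \tau_0}$ is bounded, or that $N \le 3$ and $\nabla u$ is bounded in $\Omega \cap \set{y < 2\tau_0}$. Then
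\[
u \le u_\tau \quad \text{in } \Omega \cap \set{y < \tau} \quad \text{for all } \tau \le \tau_0,
\]
and $\dy u > 0$ at every point of $\Omega \cap \set{y < \tau_0}$ where $\nabla u \ne 0$. In particular, if $\Omega$ is bounded, convex in $y$, and symmetric about $\set{y = \tau_0}$, then $u$ is symmetric about this hyperplane.
\end{theorem}

Condition \eqref{H} holds if $f \ge 0$, if $f$ is nondecreasing as in \eqref{TM}, or if $p \le 2$ and $f$ is locally Lipschitz. It cannot be dropped: for $p > 2$ there are nonradial solutions in a ball with $f \in C^1$ (see \cite{Br,CWZ}). Next we remove the restriction on the dimension in the half-space $\R^N_+ = \set{y > 0}$.

\begin{theorem} \label{Theorem 2}
Let $p > 2$ and $N \ge 2$. Let $f$ be locally Lipschitz on $[0,\infty)$ and satisfy \eqref{H}, and suppose that each positive zero of $f$ has a neighborhood in which either $f$ is nonincreasing or $f'$ has a positive lower bound. Let $u$ be a solution of \eqref{P} in $\R^N_+$ that is bounded in every strip $\set{0 < y < T}$. Assume one of the following:
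\begin{enumerate}
\item[$(i)$] $f(t)/t^{p-1}$ has a limit in $[0,\infty]$ as $t \downarrow 0$,
\item[$(ii)$] near $0$, $f$ is nonincreasing and $f(t) \ge - C t^{p-1}$,
\item[$(iii)$] $\inf_{x'} \dy u(x',0) > 0$.
\end{enumerate}
Then $\dy u \ge 0$ in $\R^N_+$. Moreover, $\dy u(x) > 0$ unless $u(x)$ is a zero of $f$ near which $f$ is nonincreasing.
\end{theorem}

\begin{corollary} \label{Corollary}
Let $p > 2$. Problem \eqref{P} has no bounded solution in $\R^N_+$ if
\begin{enumerate}
\item[$(a)$] $N \ge 2$ and $f(t) = t^q - t^{p-1}$ with any $q > p - 1$, or
\item[$(b)$] $N \le 3$ and $f = g - \mu$, where $\mu > 0$, $g \in C^1[0,\infty)$, and $g(t)/t^{p-1}$ is nondecreasing.
\end{enumerate}
\end{corollary}

To our knowledge, these results are new for $p > 2$ even for $f(t) = t^q - 1$ and $f(t) = t^q - t^{p-1}$. Part $(b)$ covers \eqref{TM} with $N = 3$. It is a quasilinear analog of the result of \cite{BCN} for $-\Delta u = u - 1$.

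The proofs run as follows. The inequality $u \le u_\tau$ can fail only if some vertical chord of a set $\set{u > t}$ has its center below $\tau$. In the variables $(x',t)$ the nonlinearity is just a source term, which is the same at both ends of a chord. This leads to a Caccioppoli inequality for the centers in which $f$ does not appear (Lemma \ref{Lemma energy}). It forces the gradients at the two ends to be mirror images. The idea of displacing chords, and the mirror condition, come from Brock's continuous Steiner symmetrization \cite{Br} (see also \cite{BS}), of which our inequality is a localized infinitesimal form. We then show that such symmetric chords cannot exist (Lemma \ref{Lemma rigid}). For $N \ge 4$ the Caccioppoli inequality alone does not suffice in a half-space. There we count the unit cells over which comparison fails, and show that each of them carries a definite amount of energy. This uses the following maximum principle.

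\begin{theorem} \label{Theorem 3}
Let $p > 2$, let $f$ be locally Lipschitz, and let $v \in C^1$ solve $- \Delta_p\, v = f(v)$ in an open set, with $\dy v > 0$ wherever $\nabla v \ne 0$. If $f(m) \ne 0$, or if $f'$ has a positive lower bound near $m$, then $v$ is constant near each of its critical points at the level $m$.
\end{theorem}

The case $f(m) \ne 0$ goes back to \cite{DS2}. The new case is that of a zero of $f$, where the weighted Sobolev inequality comes from the monotonicity of $v$ itself.

Theorems \ref{Theorem 3}, \ref{Theorem 1}, and \ref{Theorem 2} are proved in Sections \ref{S2}, \ref{S3}, and \ref{S4}, respectively. For $N \ge 4$ we leave open whether $(iii)$ can be omitted when $f(0) < 0$, and whether other types of zeros can be allowed.

\section{Proof of Theorem \ref{Theorem 3}} \label{S2}

We begin with a Sobolev inequality for H\"older continuous weights.

\begin{lemma} \label{Lemma Sob}
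Let $B$ be a ball and let $\rho : B \to [0,1]$ be H\"older continuous with exponent $\alpha \in (0,1]$. There are $q > 2$ and $C$, depending only on $B$, $\alpha$, and the H\"older constant, such that
\[
\left(\int_B \rho\, |\varphi|^q\, dx\right)^{2/q} \le C \left(\int_B \rho\, |\nabla \varphi|^2\, dx + \int_{\set{\rho > 0}} \varphi^2\, dx\right)
\]
for all Lipschitz $\varphi$ with compact support in $B$.
\end{lemma}

\begin{proof}
We may assume that the sum in parentheses on the right is at most $1$. Let $E_j = \set{2^{-j-1} < \rho \le 2^{-j}}$ and $\eta_j = (1 - C_0\, 2^{j/\alpha} \dist(\cdot,E_j))^+$, with $C_0$ so large that $\rho \ge 2^{-j-2}$ in $B \cap \supp \eta_j$. Then $\|\eta_j \varphi\|_{H^1} \le C\, 2^{j/\alpha}$. So $\|\varphi\|_{L^{q_0}(E_j)} \le C\, 2^{j/\alpha}$ for a fixed $q_0 > 2$, while $\|\varphi\|_{L^2(E_j)} \le 1$. By interpolation, $\int_{E_j} |\varphi|^q\, dx \le C\, 2^{j/2}$ if $q > 2$ is close to $2$. Multiply by $2^{-j}$ and sum over $j \ge 0$.
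\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem 3}]
Suppose that $x_0$ is a critical point with $v(x_0) = m$ that is a limit of noncritical points. All balls will be centered at $x_0$. Take $r$ so small that either $|f| \ge c$ or $f' \ge c$ on $v(B_{3r})$, where $c > 0$. For small $s > 0$, set
\[
h = \frac{v(\cdot + s e_N) - v}{s}, \qquad \rho = \big(|\nabla v| + |\nabla v(\cdot + s e_N)|\big)^{p-2}.
\]
Then $h \ge 0$, and $h > 0$ wherever $\rho > 0$. The weights $\rho$ are uniformly H\"older continuous by \cite{To}, and we may assume that $\rho \le 1$. In $B_{2r}$ we have
\begin{equation} \label{lin}
- \divg(M \nabla h) = \kappa h, \qquad C^{-1} \rho\, I \le M \le C \rho\, I,
\end{equation}
where $M$ is symmetric and $\kappa$ is a bounded difference quotient of $f$. No constant below depends on $s$ or $\eps$.

We claim that
\begin{equation} \label{Hardy}
\int_{\set{\rho > 0}} \varphi^2\, dx \le C \int \rho\, |\nabla \varphi|^2\, dx
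\end{equation}
for Lipschitz $\varphi$ with compact support in $B_{2r}$. If $f' \ge c$, testing \eqref{lin} with $\varphi^2/(h + \eps)$ gives $c \int \varphi^2 h/(h + \eps)\, dx \le \int M \nabla \varphi \cdot \nabla \varphi\, dx$, and we let $\eps \to 0$. If $|f| \ge c$, the equation for $v$ gives
\begin{equation} \label{L1}
c \int \phi\, dx \le \int |\nabla v|^{p-1} |\nabla \phi|\, dx \le C \int \rho\, |\nabla \phi|\, dx
\end{equation}
for test functions $\phi \ge 0$, and we take $\phi = \varphi^2$.

Let $z = - \log(h + \eps)$. Testing \eqref{lin} with $\phi/(h + \eps)$, where $\phi \ge 0$, gives
\[
\int M \nabla z \cdot \nabla \phi\, dx \le \int \kappa^- \phi\, dx \le C \int \rho\, |\nabla \phi|\, dx,
\]
since either $\kappa^- = 0$ or \eqref{L1} holds. Taking $\phi = \eta^2 (z - k)^+$ with a cutoff function $\eta$, and using \eqref{Hardy} and Lemma \ref{Lemma Sob}, we get
\[
\left(\int \rho\, |\eta\, (z - k)^+|^q\, dx\right)^{2/q} \le C \int_{\set{z > k}} \rho \left(|\nabla \eta|^2 (z - k)^2 + \eta^2\right) dx.
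\]
Now we apply De Giorgi's iteration. For $k \ge 1$, let $k_j = k(1 - 2^{-j})$, $r_j = r(1 + 2^{-j})$, and $Y_j = k^{-2} \int_{B_{r_j}} \rho\, [(z - k_j)^+]^2\, dx$. The H\"older and Chebyshev inequalities give $Y_{j+1} \le C^{j+1}\, Y_j^{2 - 2/q}$, so $Y_j \to 0$ if $Y_0$ is small. Hence
\[
z \le C + C \left(\int_{B_{2r}} \rho\, (z^+)^2\, dx\right)^{1/2} \quad \text{in } B_r \cap \set{\rho > 0},
\]
and by continuity this also holds at $x_0$. Letting $s \to 0$ gives
\[
\log \frac{1}{\eps} \le C + C \left(\int_{B_{2r}} |\nabla v|^{p-2} \Big(\log^+ \frac{1}{\dy v + \eps}\Big)^2 dx\right)^{1/2}.
\]
Since $\dy v > 0$ where $\nabla v \ne 0$, the right-hand side is $o(\log(1/\eps))$ as $\eps \to 0$ by dominated convergence, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{Theorem 1}} \label{S3}

First we fix some notation. For $\eps \in [0,1]$ and $\xi = (\xi',\xi_N),\, \zeta \in \R^N$, let
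\begin{gather*}
L(\xi) = \frac{(\eps + |\xi|^2)^{p/2} - \eps^{p/2}}{p}, \qquad A = (A',A_N) = \nabla L, \qquad H(\xi) = \xi \cdot A(\xi) - L(\xi),\\
V = (A',H), \qquad \mathcal B(\zeta,\xi) = L(\zeta) - L(\xi) - A(\xi) \cdot (\zeta - \xi).
\end{gather*}
We take $\eps = 0$ except when working with polynomials. Note that $H \ge 0$, that $V$ is even in $\xi_N$, and that
\begin{equation} \label{id}
(- \zeta',1) \cdot V(\xi) = \mathcal B(\zeta,\xi) - L(\zeta) + A_N(\xi)\, \zeta_N.
\end{equation}
With $\varrho = (\eps + |\xi|^2 + |\zeta|^2)^{(p-2)/2}$, we have the standard inequalities
\begin{equation} \label{std}
|A(\xi) - A(\zeta)| \le C \varrho\, |\xi - \zeta|, \qquad \varrho\, |\xi - \zeta|^2 \le C\, \mathcal B(\xi,\zeta).
\end{equation}

Let $v$ be continuous, and $C^1$ near $\set{v \ge t}$. Let $v(x',0) < t$ and $\delta \ge 0$. Suppose $I$ is a bounded component of $\set{y > 0 : v(x',y) > t}$ in which $v(x',\cdot)$ exceeds $t + \delta$ somewhere, and put
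\[
a = \inf \set{y \in I : v(x',y) > t + \delta}, \qquad b = \sup I, \qquad c = (a + b)/2.
\]
We call $(a,b)$ a {\em $\delta$-chord} of $v$ at $(x',t)$, and $c$ its {\em center}. It is {\em regular} if $\dy v \ne 0$ at $a$ and at both ends of $I$, and $v < t + \delta$ in the part of $I$ below $a$. Set
\[
\xi = \nabla v(x',a), \qquad \zeta = \big(\nabla_{x'} v(x',b),\, - \dy v(x',b)\big).
\]
For a regular $\delta$-chord, $\xi_N, \zeta_N > 0$, and we define
\[
D = \frac{\mathcal B(\xi,\zeta)}{2 \xi_N} + \frac{\mathcal B(\zeta,\xi)}{2 \zeta_N} \ge 0.
\]
The symbol $\sum$ will denote the sum over all regular $\delta$-chords at $(x',t)$. Let
\[
E_{\delta,\tau}[v](x') = \int_0^\infty \sum (\tau - c)^+ D\, dt.
\]
Regular $\delta$-chords persist under small changes of $\delta \ge 0$ and small $C^1$ perturbations of $v$. So, by Fatou's lemma, $E_{\delta,\tau}[v](x')$ is lower semicontinuous in $(v,\delta,\eps)$.

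A $0$-chord is just a bounded component of a superlevel set on a vertical line, and is called a {\em chord}. It is {\em symmetric} if $\xi = \zeta$. By Sard's theorem in one variable, every chord is a limit of regular chords at higher levels. Consequently,
\begin{equation} \label{sym}
E_{0,\tau}[v] = 0 \text{ a.e.} \implies \text{all chords of $v$ with $t > 0$ and $c < \tau$ are symmetric}.
\end{equation}
Positive values of $\delta$ will only be needed in Section \ref{S4}.

\begin{lemma} \label{Lemma poly}
Let $\eps, \tau > 0$, $\delta \ge 0$, and $\psi(c) = [(\tau - c)^+]^2$. Let $P$ be a polynomial whose leading term in $y$ is a negative constant times a positive even power of $y$. Using the $\delta$-chords of $P$, set
\[
W = (W',W_t) = \sum \psi(c)\, (V(\xi) - V(\zeta)), \qquad g = - \divg A(\nabla P).
\]
Then, in the sense of distributions in $\set{(x',t) : t > P(x',0)}$,
\begin{equation} \label{div}
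\divg_{x',t} W \ge \sum \Big[|\psi'(c)|\, D - \psi(c)\, \big(g(x',a) - g(x',b)\big)\Big].
\end{equation}
\end{lemma}

\begin{proof}
Let $\Sigma$ be the closed set of all $(x',t)$ such that $t$ or $t + \delta$ is a critical value of $P(x',\cdot)$. Off $\Sigma$, all $\delta$-chords are regular, and $a$ and $b$ are smooth functions of $(x',t)$ with
\begin{equation} \label{ab}
\nabla a = (- \xi',1)/\xi_N, \qquad \nabla b = - (- \zeta',1)/\zeta_N.
\end{equation}
Since $\dy [H(\nabla P)] = \nabla P \cdot \dy [A(\nabla P)]$, the chain rule gives
\begin{equation} \label{divV}
\divg_{x',t} V(\xi) = \divg_{x'} A' + \frac{\dy H - \xi' \cdot \dy A'}{\xi_N} = - g(x',a).
\end{equation}
Likewise $\divg_{x',t} V(\zeta) = - g(x',b)$. By \eqref{id} and \eqref{ab},
\begin{align*}
\nabla a \cdot (V(\xi) - V(\zeta)) & = - \mathcal B(\xi,\zeta)/\xi_N + A_N(\xi) - A_N(\zeta),\\
\nabla b \cdot (V(\xi) - V(\zeta)) & = - \mathcal B(\zeta,\xi)/\zeta_N - A_N(\xi) + A_N(\zeta).
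\end{align*}
So $\nabla c \cdot (V(\xi) - V(\zeta)) = - D$, and \eqref{div} is an equality off $\Sigma$.

By semialgebraic decomposition (see \cite{BCR}), there is a closed semialgebraic set $S \subset \R^{N-1}$ of dimension at most $N - 2$ with the following property. Locally off $S$, the critical points $y_i(x')$ of $P(x',\cdot)$ are analytic in $x'$, and any two of the functions $P(x',y_i(x'))$, $P(x',y_j(x')) - \delta$ are identical or nowhere equal. Thus, away from $\Sigma_0 = \Sigma \cap (S \times \R)$, the set $\Sigma$ is locally a graph $t = t_0(x')$, and $\nabla P = \gamma := (\nabla t_0,0)$ at every critical point of $P(x',\cdot)$ with value $t_0$ or $t_0 + \delta$. We show that $W \cdot (- \nabla t_0,1)$ has a nonnegative jump as $t$ increases through $t_0$.

Fix $x'$ and put $\beta(y) = \mathcal B(\gamma,\nabla P(x',y)) \ge 0$, which vanishes at the critical points just mentioned. Let $J$ be a component of $\set{y > 0 : P \ge t_0}$ on which $\max P \ge t_0 + \delta$. As $t \uparrow t_0$, there is exactly one $\delta$-chord for each such $J$. It tends to $(a,b)$, where $a$ is the first point of $J$ with $P \ge t_0 + \delta$ and $b = \max J$. As $t \downarrow t_0$, the $\delta$-chords in $J$ tend to the $\delta$-chords $(a_1,b_1), \dots, (a_k,b_k)$ at the level $t_0$, listed in increasing order, with $k \ge 0$. By \eqref{id}, the contribution of $J$ to the jump is
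\[
\sum_{j=1}^k \psi(c_j)\, (\beta(a_j) - \beta(b_j)) - \psi(c)\, (\beta(a) - \beta(b)).
\]
If $\beta(a) > 0$, then $\dy P(x',a) > 0$, so $k \ge 1$, $a_1 = a$, and $\psi(c_1) \ge \psi(c)$. If $\beta(b_j) > 0$, then $j = k$, $b_k = b$, and $\psi(c_k) \le \psi(c)$. So the jump is nonnegative. Integrating by parts over $\set{|t - t_0| > r}$ and letting $r \to 0$, we obtain \eqref{div} off $\Sigma_0$.

Finally, $\Sigma_0 \subset \R^N$ is closed and semialgebraic of dimension at most $N - 2$. So it can be removed by cutoff functions whose gradients tend to zero in $L^1_{\rm loc}$. Since $W$ and the terms containing $g$ are locally bounded and $D \ge 0$, the lemma follows.
\end{proof}

Next we pass to solutions. For a solution $u$ of \eqref{P}, let $\Pi(x')$ be the set of all pairs $0 \le a \le b$ with $a + b \le 2\tau$, $u(x',b) > 0$, and $u(x',a) = u(x',b) + \delta$. Set
\[
X_{\delta,\tau} = \set{x' : \Pi(x') \ne \emptyset}, \qquad \omega_{\delta,\tau}(x') = \sup_{(a,b) \in \Pi(x')} \big[f(u(x',a)) - f(u(x',b))\big]^+,
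\]
with $\omega_{\delta,\tau} = 0$ off $X_{\delta,\tau}$. Note that $\omega_{0,\tau} = 0$.

\begin{lemma} \label{Lemma energy}
Let $\tau_0$ be admissible, $0 < \tau < \tau_0$, $\delta \ge 0$, and $\eta \in C^\infty_0(\R^{N-1})$. Then
\[
\int \eta^2 E_{\delta,\tau}[u]\, dx' \le C \int_{X_{\delta,\tau}} |\nabla \eta|^2\, dx' + C \int \eta^2\, \omega_{\delta,\tau}\, dx',
\]
where $C$ depends only on $N$, $p$, $\tau$, and a bound for $|\nabla u|$ in $Q = \supp \eta \times [0,2\tau]$.
\end{lemma}

\begin{proof}
Fix a small $\sigma > 0$. Let $K = Q \cap \set{u \ge \sigma/2}$, and take a smooth open set $O$ with $K \subset O \Subset \Omega$. With $\eps = 1/k$, solve $- \divg A(\nabla v_k) = f_k$ in $O$, $v_k = u$ on $\partial O$, where the $f_k$ are smooth and tend to $f(u)$ uniformly. Then $v_k$ is smooth in $O$, and $v_k \to u$ in $W^{1,p}(O)$ by strict convexity and in $C^1_{\rm loc}(O)$ by the uniform estimates in \cite{To}. Multiply $v_k$ by a fixed cutoff function equal to $1$ near $K$, and approximate the product closely enough in $C^2(Q)$. This gives polynomials $P_k$ as in Lemma \ref{Lemma poly} such that
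\[
P_k < \sigma \text{ in } Q \setminus K, \qquad \big(P_k,\nabla P_k,- \divg A(\nabla P_k)\big) \to (u,\nabla u,f(u)) \text{ uniformly in } K.
\]
All $\delta$-chords of $P_k$ with $x' \in \supp \eta$, $t \ge \sigma$, and $c < \tau$ lie in $K$.

Test \eqref{div} with $\eta^2 \chi(t)$, where $\chi = 0$ for $t \le \sigma$, $\chi = 1$ for $t \ge 2\sigma$, and $0 \le \chi' \le 2/\sigma$. This is allowed since there are no chords for large $t$. We get
\begin{multline} \label{test}
\iint \eta^2 \chi \sum |\psi'(c)|\, D \le \iint 2 \chi\, |\eta|\, |\nabla \eta| \sum \psi(c)\, |A(\xi) - A(\zeta)|\\
+ \iint \eta^2 \chi \sum \psi(c)\, \big(g(x',a) - g(x',b)\big) + \iint \eta^2 \chi' \sum \psi(c)\, H(\zeta).
\end{multline}
In these integrals we may substitute $dt = |\dy P_k|\, dy$ at either end of the $\delta$-chords.

By \eqref{std}, $|A(\xi) - A(\zeta)|^2 \le C \varrho\, \xi_N D$. Also $\psi^2 \le C |\psi'|$ on $[0,\tau]$, and $\varrho\, \xi_N\, dt = \varrho\, \xi_N^2\, dy \le C\, dy$. So the first term on the right of \eqref{test} is at most half of the left-hand side plus $C \int_{X_k} |\nabla \eta|^2\, dx'$, where $X_k$ is the set of $x'$ over which $P_k$ has a $\delta$-chord with $t \ge \sigma$ and $c < \tau$. For fixed $x'$, limits of such $\delta$-chords belong to $\Pi(x')$. Hence $\limsup_k X_k \subset X_{\delta,\tau}$, and the upper limit of the second term is at most $C \int \eta^2\, \omega_{\delta,\tau}\, dx'$.

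In the third term, $u(x',b) < 3\sigma$ for large $k$. By admissibility, the vertical segment of length $2(\tau_0 - \tau)$ above $(x',b)$ lies in $\Omega$. Since $u > 0$ there and $\nabla u$ is uniformly continuous, $\dy u(x',b) \ge - \theta(\sigma)$, where $\theta(\sigma) \to 0$ as $\sigma \to 0$. As $\dy P_k(x',b) < 0$, the upper limit of the third term is at most
\[
\frac{C\, \theta(\sigma)}{\sigma} \int_{Q \cap \set{u < 3\sigma}} |\nabla u|^p\, dx.
\]
The last integral is $O(\sigma)$, as we see by testing \eqref{P} with $\min \set{u,3\sigma}$ times a cutoff function. Now let $k \to \infty$, using lower semicontinuity on the left, and then let $\sigma \to 0$.
\end{proof}

Let $Z = \set{x \in \Omega : \nabla u(x) = 0}$. Away from $Z$ we have the following facts, although $f$ is only continuous.

\begin{lemma} \label{Lemma uc}
$(i)$ If two $C^1$ solutions of $- \Delta_p\, u = f(u)$ in a connected open set agree on a nonempty open subset, and one of them has no critical points, then they are equal.

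$(ii)$ If $u$ solves \eqref{P}, $x \in \Omega \setminus Z$, and $\dy u(x) = 0$, then $\dy u$ takes both signs in every neighborhood of $x$.
\end{lemma}

\begin{proof}
Near a noncritical point, $u \in W^{2,2} \cap C^{1,\alpha}$, and we may choose coordinates in which $\partial_1 u > 0$. Write the level sets as $x_1 = Y(x_2,\dots,x_N,t)$. The computation \eqref{divV}, with $x_1$ in place of $y$, gives
\[
\divg \big(\nabla \Phi(\nabla Y)\big) = f(t), \qquad \Phi(\hat{q},q_t) = \frac{1}{p}\, (1 + |\hat{q}|^2)^{p/2}\, q_t^{1-p},
\]
and the Hessian of $\Phi$ is positive definite for $q_t > 0$. The right-hand side does not depend on $x_2,\dots,x_N$. So difference quotients and Schauder estimates give $\partial_{x_i} Y \in C^{1,\alpha}$, and the equation then bounds $\partial_t^2 Y$. Hence each $\partial_{x_i} Y$, and the difference of two such functions $Y$, solves an equation $\divg(M \nabla w) = 0$ with $M$ symmetric, uniformly elliptic, and Lipschitz. Such equations satisfy the strong maximum principle and have the unique continuation property (see \cite{AKS}). Thus the interior of the coincidence set in $(i)$ is closed, which proves $(i)$.

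In $(ii)$ the direction $x_1$ can be taken horizontal. If $\dy u$ has one sign near $x$, then $\dy Y$, and hence $\dy u$, vanishes near $x$. By unique continuation this property propagates down the vertical line through $x$. Along that line $u > 0$ and $\nabla u \ne 0$ stay constant, so the line never leaves $\Omega$, a contradiction.
\end{proof}

We call a chord of $u$ {\em low} if $t > 0$ and $c < \tau_0$.

\begin{lemma} \label{Lemma crit}
Let $u$ solve \eqref{P}, and suppose that all its low chords are symmetric. Let $x = (x',y) \in \Omega$ and $\dy u(x) = 0$. Then $x \in Z$ in each of the following cases:
\begin{enumerate}
\item[$(i)$] $x$ is the upper end of a low chord,
\item[$(ii)$] $y < \tau_0$, and $u \ge u(x)$ on some vertical segment with lower end $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the set of upper ends of regular low chords. It contains every point of $\Omega$ below $\tau_0$ at which $\dy u < 0$. By \eqref{ab}, the center $c$ is locally constant in $\mathcal R$, so $u = u_c$ near each point of $\mathcal R$. We claim that
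\begin{equation} \label{refl}
\begin{minipage}{0.8\textwidth}
if a ball $B \Subset \Omega \setminus Z$ contains a point of $\mathcal R$ whose chord has center $c$, then $u = u_c$ in $B$.
\end{minipage}
\end{equation}
Indeed, by Lemma \ref{Lemma uc} $(i)$, $u_c = u \ge \inf_B u > 0$ in a component of $B \cap \set{u_c > 0}$, and this component is therefore all of $B$.

Suppose $x \notin Z$. We first show that if $z_j \in \mathcal R$ and $z_j \to x$, then the lengths of the chords ending at $z_j$ tend to zero. Otherwise we can find $B = B_r(x) \Subset \Omega \setminus Z$ and $z \in \mathcal R \cap B_{r/16}(x)$ such that $u > u(z)$ on the vertical segment of length $r/2$ below $z$. By Lemma \ref{Lemma uc} $(ii)$, there is also $w \in B_{r/16}(x)$ with $\dy u(w) > 0$.

Let $c_1$ be the center of the chord ending at $z$. Then $z_N - c_1 \ge r/4$, so $w_N - c_1 \ge (z_N - c_1)/2 \ge r/8$. By \eqref{refl}, $\dy u < 0$ at the point $w^{c_1}$, which lies below $c_1 < \tau_0$. So $w^{c_1} \in \mathcal R$, and its chord has center $c_2 < 2c_1 - w_N$. Applying \eqref{refl} to the reflected ball, we get
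\[
u(\cdot - h e_N) = u \text{ in } B, \qquad h = 2(c_1 - c_2) > 2(w_N - c_1) \ge z_N - c_1 \ge r/4.
\]
The point $z - h e_N$ lies below $c_1$, so it belongs to $\mathcal R$. We can therefore repeat the argument indefinitely with the translates of $B$, $z$, and $w$, descending by at least $r/4$ each time. This contradicts $\Omega \subset \set{y > 0}$.

Case $(i)$ now follows by approximating the given chord by regular ones. In case $(ii)$, Lemma \ref{Lemma uc} $(ii)$ provides $z_j \in \mathcal R$ with $z_j \to x$. The centers of their chords tend to $y$, so $u(\cdot,y + s) = u(\cdot,y - s)$ near $x$ by \eqref{refl}. Hence $u \ge u(x)$ on a short segment below $x$ as well. If $u$ were not constant on this segment, the segment would contain the upper end of a low chord with $\dy u = 0$, contrary to $(i)$. So $u$ is constant on a vertical segment around $x$. The same reasoning then shows that $u$ is even, in a fixed ball, about the horizontal plane through each nearby point of this segment. Thus $\dy u = 0$ near $x$, contrary to Lemma \ref{Lemma uc} $(ii)$.
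\end{proof}

\begin{lemma} \label{Lemma rigid}
Assume \eqref{H}, let $\tau_0$ be admissible, and let $u$ solve \eqref{P}. If all low chords of $u$ are symmetric, then $u$ has no low chords.
\end{lemma}

\begin{proof}
Suppose there is a low chord. Then there is a regular one, say at $(x_0',t_0)$, with center $c_0$. Choose $\tau_1 < c_0 < \tau_2 < \tau_0$, $t_1 > t_0$, and a small ball $B'$ around $x_0'$ such that $u > t_1$ in $B' \times [\tau_1,\tau_2]$. For $x' \in B'$ and $0 < t < t_1$, let $(a(x',t),b(x',t))$ be the component of $\set{u(x',\cdot) > t}$ containing $[\tau_1,\tau_2]$, where possibly $b = \infty$. Let $\bar{c}(x',t)$ be $(a + b)/2$ truncated to the interval $[\tau_1,\tau_2]$.

We claim that $\bar{c}$ does not depend on $x'$. For $\tau \in [\tau_1,\tau_2]$ and $y < \tau$, set
\[
\widetilde{u}(x',y) = \min_{0 \le s \le 1}\, u(x',y + 2s(\tau - y)).
\]
This function is locally Lipschitz and nondecreasing in $y$. Let $x$ be a point of differentiability with $x' \in B'$ and $t = \widetilde{u}(x) \in (0,t_1)$. Then $\nabla \widetilde{u}(x) = (\nabla_{x'} u,(1 - 2s)\, \dy u)$, evaluated at any minimizer.

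If $\dy \widetilde{u}(x) = 0$, then $\dy u = 0$ at all minimizers. The lowest one is $x$ itself or the upper end of a low chord, so $\nabla \widetilde{u}(x) = 0$ by Lemma \ref{Lemma crit}. If $\dy \widetilde{u}(x) > 0$, then there are no minimizers with $0 < s < 1$, so $y = a(x',t)$ or $2\tau - y = b(x',t)$. In the latter case $(a,b)$ is low and hence symmetric. So in both cases $\nabla \widetilde{u}(x) = \xi := \nabla u(x',a(x',t))$.

Put $d_\tau = \min \set{\tau - a,b - \tau}$. For $\chi \in C^\infty_0(0,t_1)$,
\[
\int \chi(t)\, d_\tau(x',t)\, dt = \int_0^\tau \int_0^{\widetilde{u}(x',y)} \chi(t)\, dt\, dy.
\]
This is a Lipschitz function of $x'$, and by the above its gradient is, a.e.,
\[
\int_0^\tau \chi(\widetilde{u})\, \nabla_{x'} \widetilde{u}\, dy = \int \chi(t)\, \frac{\xi'}{\xi_N}\, dt.
\]
The right-hand side is independent of $\tau$. Since $d_{\tau_2} - d_{\tau_1} = 2\bar{c} - \tau_1 - \tau_2$, it follows that $\int \chi\, \bar{c}\, dt$ is constant in $B'$. The claim follows because $\bar{c}$ is right-continuous in $t$.

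By \eqref{ab}, $\bar{c}(t) = c_0$ for $t$ near $t_0$. By admissibility and since $u > 0$ in $\Omega$, $\bar{c}(t) = \tau_2$ for small $t$. Let $m \in (0,t_0)$ be the smallest number such that $\bar{c} = c_0$ on $[m,t_0]$. For each $x' \in B'$, $(a(x',m),b(x',m))$ is a chord with center $c_0$. It is not regular, since otherwise $\bar{c} = c_0$ slightly below $m$. So, by symmetry and Lemma \ref{Lemma crit} $(i)$,
\begin{equation} \label{ends}
\nabla u(x',a(x',m)) = \nabla u(x',b(x',m)) = 0 \quad \text{for all } x' \in B'.
\end{equation}

The function $b(\cdot,m)$ is lower semicontinuous. Minimizing $b(x',m) + k\, |x' - x_0'|^2$ for large $k$, we find a ball in $\set{u > m}$ whose boundary contains one of the points in \eqref{ends}. If $f(m) \ge 0$, this contradicts the Hopf lemma of V\'azquez \cite{Va}, in view of \eqref{H}. So $f(m) < 0$.

Now let $\underline{u}(x',y) = \min_{y \le s \le c_0} u(x',s)$, and consider the open set where $x' \in B'$, $y < c_0$, and $0 < \underline{u} < t_1$. At a point $x$ of this set, Lemma \ref{Lemma crit} shows that the lowest minimizer either belongs to $Z$, or is $x$ itself with $\dy u(x) > 0$. In the second case no chord starting at $x$ ends at or below $c_0$, since it would be symmetric and $u$ would then drop below $\underline{u}(x)$. So $\underline{u} = u$ near $x$ in that case. Thus $G = \set{\underline{u} = u} \setminus Z$ is open, $\dy \underline{u} > 0$ in $G$, and $\nabla \underline{u} = 0$ a.e.\ off $G$. Since $\nabla u = 0$ on the relative boundary of $G$, it follows that $\underline{u} \in C^1$, with $\nabla \underline{u} = 0$ off $G$.

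Touching the closed set $\set{\underline{u} \ge m}$ from below with a paraboloid as before, we find a point $x_1 = (x_1',y_1)$ with $\underline{u}(x_1) = m$ and $y_1 \le a(x_1',m)$, and a ball $B \subset \set{\underline{u} < m}$ with $x_1 \in \partial B$. Either $y_1 = a(x_1',m)$, or $\underline{u} = m$ on a segment above $x_1$. In both cases $x_1 \notin G$, so $\nabla \underline{u}(x_1) = 0$.

Shrink $B$ so that $f(\underline{u}) < 0$ in $B$. Let $\phi$ be a radial, strictly increasing, $p$-harmonic function in an annulus with outer boundary $\partial B$, such that $\phi = m$ on $\partial B$ and $\phi \ge \underline{u}$ on the inner boundary. Suppose $\underline{u} - \phi$ has a positive maximum. Since $\nabla \phi \ne 0$, the set of maximum points is a compact subset of $G$, near which $\Delta_p\, \underline{u} > 0$. This is impossible by the weak comparison principle. So $\underline{u} \le \phi$, which gives $\nabla \underline{u}(x_1) \ne 0$, a contradiction.
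\end{proof}

We can now complete the proof.

\begin{proof}[Proof of Theorem \ref{Theorem 1}]
Let $\tau < \tau_0$ and apply Lemma \ref{Lemma energy} with $\delta = 0$. In the first case $X_{0,\tau}$ is bounded, and we take $\eta = 1$ on a large ball. In the second case $N - 1 \le 2$, and as in \cite{BCN} we take logarithmic cutoff functions $\eta \to 1$ with $\int |\nabla \eta|^2\, dx' \to 0$. In both cases $E_{0,\tau}[u] = 0$ a.e. By \eqref{sym} and Lemma \ref{Lemma rigid}, $u$ has no low chords.

If $u(x) > t > u(x^\tau)$ with $y < \tau \le \tau_0$, then the chord through $x$ at the level $t$ is low. Hence $u \le u_\tau$. In particular, $\dy u \ge 0$ below $\tau_0$, and the strict inequality off $Z$ follows from Lemma \ref{Lemma uc} $(ii)$. In the symmetric case we apply the result to $u_{\tau_0}$ as well.
\end{proof}

\section{Proof of Theorem \ref{Theorem 2}} \label{S4}

In this section $f$ and $u$ are as in Theorem \ref{Theorem 2}. Every $\tau_0$ is now admissible, and $u$ is bounded in $C^{1,\alpha}$ of each closed strip by \cite{Li,To}. We say that $x'$ is {\em $\tau$-bad} if there are $0 \le a < b$ with
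\begin{equation} \label{bad}
a + b \le 2\tau, \qquad u(x',a) > u(x',b), \qquad f(u(x',a)) > f(u(x',b)).
\end{equation}
First we show that there is a definite amount of energy near each bad point.

\begin{lemma} \label{Lemma gap}
For each $\tau > 0$ there is $T \ge \tau$ such that
\[
\int_{B_T(x_0')} E_{\delta,T}[u]\, dx' \ge \frac{1}{T}
\]
whenever $x_0'$ is $\tau$-bad and $0 \le \delta \le 1/T$.
\end{lemma}

\begin{proof}
Suppose this fails for all large integers $T = j$, with $x_j'$, $\delta_j \le 1/j$, and $a_j, b_j$ as in \eqref{bad}. Along a subsequence, $u_j(x',y) = u(x' + x_j',y)$ converges in $C^1_{\rm loc}(\overline{\R^N_+})$ to a nonnegative solution $v$ of the equation, and $a_j \to a$, $b_j \to b$. By lower semicontinuity, $E_{0,s}[v] = 0$ a.e.\ for all $s$, so all chords of $v$ at positive levels are symmetric by \eqref{sym}. There are $y_j \in (a_j,b_j)$ with
\begin{equation} \label{neg}
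\dy u_j(0,y_j) < 0,
\end{equation}
and we may assume that $y_j \to y_0$.

Suppose first that $v \not\equiv 0$. We claim that $v > 0$ in $\R^N_+$ and $\dy v > 0$ on $\set{y = 0}$. In cases $(i)$ and $(ii)$ this follows from \cite{Va}. In case $(iii)$ the second assertion is clear. If $v(x',\cdot)$ had a first positive zero $y_1$, then letting $t \to 0$ in the symmetry of the chords would give $\dy v(x',0) = - \dy v(x',y_1) = 0$. This proves the claim.

By Lemma \ref{Lemma rigid}, $v$ has no chords, so $\dy v \ge 0$. By Lemma \ref{Lemma uc} $(ii)$, $\dy v > 0$ wherever $\nabla v \ne 0$. By \eqref{bad}, $v(0,\cdot)$ equals a constant $m$ on $[a,b]$. By \eqref{neg}, $(0,y_0)$ is an interior critical point, so $m > 0$. If Theorem \ref{Theorem 3} applied to $m$, the set of critical points at the level $m$ would be open and closed in $\R^N_+$, which is impossible. So $m$ is a zero near which $f$ is nonincreasing. This contradicts \eqref{bad} for large $j$.

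Now suppose that $v \equiv 0$. This is impossible in case $(iii)$, and it contradicts \eqref{bad} in case $(ii)$. In case $(i)$, let $\ell$ be the limit of $f(t)/t^{p-1}$. If $\ell > 0$, fix $\ell' \in (0,\ell)$ and a ball compactly contained in $\R^N_+$ whose first Dirichlet eigenvalue is less than $\ell'$. For large $j$ we have $u_j > 0$ and $- \Delta_p\, u_j \ge \ell'\, u_j^{p-1}$ in this ball, contrary to Picone's inequality.

If $\ell = 0$, we normalize as in \cite{FMS}. The functions $w_j = u_j/u_j(0,1)$ satisfy $|\Delta_p\, w_j| \le o(1)\, w_j^{p-1}$ on bounded sets. Harnack's inequality \cite{Tr} gives $w_j \le C y^{-C}$ on such sets, so a small power of $w_j$ is bounded in $L^1$ there. The local maximum principle for subsolutions then bounds $w_j$ up to the boundary. So a subsequence converges in $C^1_{\rm loc}(\overline{\R^N_+})$ to a nonnegative $p$-harmonic function that vanishes on $\set{y = 0}$ and equals $1$ at $(0,1)$. By \cite{KSZ}, the only such function is $y$. This contradicts \eqref{neg}.
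\end{proof}

Next we show that $u \le u_s$ almost holds far from the bad points.

\begin{lemma} \label{Lemma clear}
For each $\tau > 0$ there is $C$ such that, for $0 < \delta \le 1$, every point of $X_{\delta,\tau}$ is within distance $C \delta^{-Np}$ of a $\tau$-bad point.
\end{lemma}

\begin{proof}
Let $x_0' \in X_{\delta,\tau}$, and suppose that $B_d(x_0')$ contains no $\tau$-bad points, where $d \ge 2$. For some $s \in (0,\tau]$, the function $w = (u - u_s)^+$ on $\set{0 \le y \le s}$ takes the value $\delta$ at a point above $x_0'$. It vanishes for $y = 0$ and $y = s$, and $f(u) \le f(u_s)$ wherever $w > 0$ and $x' \in B_d(x_0')$.

Let $\eta(x')$ be a cutoff function for $B_d(x_0')$ with $\eta = 1$ on $B_{d/2}(x_0')$ and $|\nabla \eta| \le C/d$. Put $k = (N - 1)(p - 1)$ and $l = k + p - 1 = N(p - 1)$. Test the difference of the equations for $u$ and $u_s$ with $w^k \eta^l$. Since $p > 2$ and the gradients are bounded,
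\[
\int w^{k-1} |\nabla w|^p\, \eta^l\, dx \le \frac{C}{d} \int (w \eta)^k\, dx.
\]
Let $J = \int (w \eta)^l\, dx$. The Poincar\'e inequality in $y$ and the H\"older inequality give $J \le C d^{-1} J^{1 - 1/N} d^{(N-1)/N}$, so $J \le C/d$. On the other hand, $w$ extended by zero is Lipschitz, so $J \ge c\, \delta^{l+N} = c\, \delta^{Np}$. Hence $d \le C \delta^{-Np}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem 2}]
Let $n(\tau,R)$ be the number of cubes $z + [0,1]^{N-1}$, with $z \in \mathbb Z^{N-1}$ and $|z| \le R$, that contain a $\tau$-bad point. Fix $\tau$ and let $T$ be as in Lemma \ref{Lemma gap}. For large $R$, take
\[
\delta = R^{- \gamma}, \qquad \gamma = \frac{1}{N^2 p}.
\]
Then $\delta^{-Np} = R^{1/N}$, so Lemma \ref{Lemma clear} gives $|X_{\delta,T} \cap B_{3R}| \le C R\, n(T,4R)$. Moreover, $\omega_{\delta,T} \le C \delta$, and $\omega_{\delta,T}$ vanishes at points that are not $T$-bad. Apply Lemma \ref{Lemma energy} with $\eta = 1$ on $B_{2R}$, $\supp \eta \subset B_{3R}$, and $|\nabla \eta| \le 2/R$. Together with Lemma \ref{Lemma gap}, this gives
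\[
n(\tau,R) \le C \int_{B_{2R}} E_{\delta,T}[u]\, dx' \le C\, (R^{-1} + \delta)\, n(T,4R) \le C R^{- \gamma}\, n(T,4R)
\]
for all large $R$, with $C$ independent of $R$.

Iterate this $j$ times, where $j \gamma > N - 1$, and use the trivial bound $n(\cdot,4^j R) \le C R^{N-1}$. It follows that $n(\tau,R) \to 0$ as $R \to \infty$. So there are no $\tau$-bad points, and $X_{\delta,\tau} = \emptyset$ for all $\tau$ and all $\delta \in (0,1]$ by Lemma \ref{Lemma clear}. This means that $u$ is nondecreasing in $y$. The last assertion follows from Lemma \ref{Lemma uc} $(ii)$ and Theorem \ref{Theorem 3}, as in the proof of Lemma \ref{Lemma gap}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Corollary}]
Let $u$ be a bounded solution, so that $\nabla u$ is bounded. Set $k(t) = t^2 f'(t) - (p - 1)\, t f(t)$. Then $k(t) = (q - p + 1)\, t^{q+1}$ in case $(a)$, and $k(t) \ge (p - 1)\, \mu t$ in case $(b)$. In particular, $f' > 0$ at the positive zeros of $f$. So $\dy u > 0$ in $\R^N_+$, by Theorem \ref{Theorem 2} in case $(a)$, and by Theorems \ref{Theorem 1} and \ref{Theorem 3} in case $(b)$.

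Testing the linearized equation for $\dy u$ with $\varphi^2/\dy u$ gives
\[
\int f'(u)\, \varphi^2\, dx \le \int DA(\nabla u)\, \nabla \varphi \cdot \nabla \varphi\, dx.
\]
By approximation we may take $\varphi = u \eta$ with $\eta = e^{- \eps |x|}$. Subtracting $p - 1$ times the equation tested with $u \eta^2$, we get
\begin{equation} \label{st}
\int k(u)\, \eta^2\, dx \le C \eps^2 \int |\nabla u|^{p-2} u^2 \eta^2\, dx.
\end{equation}
In case $(b)$ the right-hand side is at most $C \eps^2 \int u \eta^2\, dx$. In case $(a)$ the equation tested with $u \eta^2$ gives $\int (|\nabla u|^p + u^p)\, \eta^2\, dx \le 2 \int u^{q+1} \eta^2\, dx$ for small $\eps$, so the right-hand side is at most $C \eps^2 \int u^{q+1} \eta^2\, dx$. In both cases \eqref{st} is impossible for small $\eps$.
\end{proof}

\end{document}
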